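\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mba}{\mathbf{a}}
\newcommand{\mbb}{\mathbf{b}}
\newcommand{\mbc}{\mathbf{c}}
\newcommand{\mbt}{\mathbf{t}}
\newcommand{\mby}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\Na}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
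\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\RG}{\operatorname{R\Gamma}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Rdim}{\operatorname{Rdim}}

\begin{document}

\title{The Rouquier dimension of Fermat hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D.~Orlov has conjectured that the derived category of a smooth variety
of dimension $d$ has Rouquier dimension $d$. We prove this for Fermat
hypersurfaces of every degree and dimension, weighted or not, in
characteristic prime to the degree. This includes the Fermat quartic
surface and the Fermat quintic threefold. Following Brun and
Fl{\o}ystad we factor the Nakayama functor into functors of one
variable. Their partial iterates carry a $t$-structure to its own
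translate in small steps, and this saves one cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a smooth quasi-projective variety of dimension $d$ over a
field $K$. The \emph{Rouquier dimension} of $D^b(\coh Y)$ is the least
number of cones needed to build all objects from a single one, when
sums, summands and translations are free. R.~Rouquier,
\cite{Rouquier}, introduced it and showed that it lies between $d$ and
$2d$. D.~Orlov, \cite[Conjecture 10]{Orlov}, conjectured that it is
always $d$.

The conjecture is known in several settings. Firstly, it holds for
affine varieties, projective spaces, quadrics and Grassmannians,
\cite{Rouquier}, and for curves, \cite{Orlov}. Secondly, it holds for
del Pezzo surfaces and some Fano threefolds, \cite{BallardFavero}, and
for some blow-ups of projective spaces, \cite{Pirozhkov}. Thirdly, it
holds for toric varieties, \cite{FaveroHuang}, \cite{HHL}. Fourthly,
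and closest to our subject, M.~Ballard, D.~Favero and L.~Katzarkov,
\cite{BFK}, prove it for the weighted Fermat hypersurface
\[ x_1^{p_1} + x_2^{p_2} + \cdots + x_n^{p_n} = 0 \]
when $\sum 1/p_j \le 1$ and the list of exponents contains one of
$(2)$, $(3,3)$, $(3,4)$ or $(3,5)$. Their method needs these small
exponents, since it rests on the finite representation type of Dynkin
quivers. For the Fermat quartic surface and the Fermat quintic
threefold it gives the bound $d+1$. Among ordinary Fermat hypersurfaces
of degree at least three and dimension at least two, the cubic surface
is the only one for which we know of an earlier proof.

\medskip
In this paper we prove Orlov's conjecture for all Fermat hypersurfaces,
with no condition on the exponents or on the dimension, provided the
characteristic does not divide the exponents, Theorem \ref{thmY}. The
Fano, Calabi--Yau and general type cases are covered by one argument.
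It applies more generally to complete intersections of $r$ Fermat
equations, and gives the upper bound $d+r-1$.

The starting point is an idea of M.~Brun and G.~Fl{\o}ystad,
\cite{BF}. They write the Nakayama functor on positively
$\mbt$-determined modules as a product of commuting functors, one for
each variable, which may be iterated separately. Each of these moves
interval modules one step along, except at the end of the range where
they wrap around, and $t_j+2$ steps give a translation. We use the
same factorization on the quotient stack of a Fermat hypersurface by
its diagonal symmetries. Following the one-variable functors on
interval sheaves, we find the aisle $\cD$ of a $t$-structure which all
of them preserve, Proposition \ref{stable}. The iterates in a single
variable then give a finite chain of aisles from $\cD$ to $\cD[1]$ in
which no step is longer than the inverse Nakayama functor. Such a
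chain bounds the Rouquier dimension, Proposition \ref{chain}. The
separate iterates are essential here. Outside the Calabi--Yau case no
nonzero power of the Nakayama functor itself is a translation.

Several ingredients come from elsewhere. The stacks are the
Geigle--Lenzing projective spaces of \cite{HIMO}. Our exceptional
collection comes from the semiorthogonal decomposition of a root
stack, \cite{IshiiUeda}, \cite{LO}, and $\cD$ is a multigraded form of
Castelnuovo--Mumford regularity. Lemma \ref{aisle} is a form of the
standard construction of $t$-structures and silting objects from
exceptional collections, see \cite{BBD} and \cite{AI}. Proposition
\ref{chain} is modelled on O.~Iyama's construction of cluster tilting
subcategories from the orbit of a shifted Serre functor, \cite{Iyama}.
Averaging over a finite group is used for the same purpose in
\cite{BFK}. We include proofs of these steps in the form we need.

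\medskip
Section 2 recalls Rouquier dimension, introduces the stacks, and
factors their Nakayama functor. Section 3 states the main results. In
Section 4 we follow the one-variable functors on interval sheaves.
Section 5 treats chains of aisles in a general triangulated category.
The main theorems are proved in Section 6.

\section{The Nakayama functor and Fermat hypersurfaces}

In this section we fix notation and collect the published results on
which the proofs depend. Throughout, $K$ is a field, categories are
$K$-linear, and $[1]$ is the translation.

\subsection{Rouquier dimension}

For classes $\cA$ and $\cB$ of objects in a triangulated category
$\cT$, let $\cA * \cB$ be the class of objects $F$ for which there is
a triangle $A \to F \to B \to A[1]$ with $A \in \cA$ and $B \in \cB$.
The operation $*$ is associative. An extension of a summand of $B$ by
a summand of $A$ is a summand of an extension of $B$ by $A$, as one
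sees by adding a split triangle.

Given an object $G$, let $\langle G \rangle_1$ consist of the summands
of finite sums of translates of $G$. Let $\langle G \rangle_m$ consist
of the summands of objects in the $m$-fold product
$\langle G \rangle_1 * \cdots * \langle G \rangle_1$.

\begin{defn}
The \emph{Rouquier dimension} $\Rdim \cT$ is the least integer
$s \geq 0$ such that $\cT = \langle G \rangle_{s+1}$ for some $G$.
\end{defn}

An exact functor $\Phi$ takes $\langle G \rangle_m$ into
$\langle \Phi G \rangle_m$. This gives the following.

\begin{lem} \label{dense}
Let $\Phi \colon \cT \to \cT'$ be an exact functor. If every object of
$\cT'$ is a summand of an object in the image of $\Phi$, then
$\Rdim \cT' \le \Rdim \cT$.
\end{lem}

For the lower bounds we use Rouquier's theorem,
\cite[Theorem 7.17]{Rouquier}: if $U$ is a reduced separated scheme of
finite type over $K$, then
\begin{equation} \label{lower}
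\Rdim D^b(\coh U) \geq \dim U.
\end{equation}

\subsection{Fermat equations and their gradings}

Fix integers $d \geq 1$ and $r \geq 1$, and put $n = d+r+1$. Fix
exponents $p_1, \ldots, p_n \geq 2$ and an $r \times n$ matrix
$(\lambda_{ij})$ over $K$ all of whose maximal minors are nonzero. Let
\[ R = K[x_1, \ldots, x_n] \Big/
   \Big( \sum_{j=1}^n \lambda_{ij} x_j^{p_j} \; : \; 1 \le i \le r \Big). \]
A hypersurface is the case $r = 1$.

Let $\eps_j$ be the $j$'th unit vector of $\Z^n$ and
$\one = \eps_1 + \cdots + \eps_n$. Let $\LL$ be the quotient of $\Z^n$
by the relations $p_i \eps_i = p_j \eps_j$, and let $\mbc \in \LL$ be
the common value of the $p_j \eps_j$. The ring $R$ is $\LL$-graded by
$\deg x_j = \eps_j$. Put
\[ B = \{ \mbb \in \N^n \; : \; b_j \le p_j - 1 \text{ for all } j \}. \]
Each element of $\LL$ is uniquely of the form $\mbb + s \mbc$ with
$\mbb \in B$ and $s \in \Z$.

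The elements $\ell_j = x_j^{p_j}$ generate a polynomial subring $C$ of
$R$ in $d+1$ variables, and any $d+1$ of the $\ell_j$ form a basis of
its linear forms. As a $C$-module $R$ is free on the monomials
$x^\mbb$ with $\mbb \in B$.

\begin{defn}
Let $\coh \XX$ be the category of finitely generated $\LL$-graded
$R$-modules modulo the modules of finite length. Let $\coh Y$ be the
corresponding category for the $\Z$-grading $\deg x_j = N/p_j$, where
$N$ is the least common multiple of the $p_j$.
\end{defn}

If all the exponents are equal, $\coh Y$ is the category of coherent
sheaves on the projective scheme $Y \subseteq \PP^{n-1}$ defined by
the equations. In general $Y$ is the corresponding substack of a
weighted projective stack. It has dimension $d$. The Geigle--Lenzing
projective space $\XX$ is its quotient by a finite diagonal group.

We write $\cO$ for $R$ as an object of $\coh \XX$, and $F(\mby)$ for
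the twist of $F$ by $\mby \in \LL$. For an $\LL$-graded module $M$ let
$\pi_* M$ be the sheaf on $\PP^d = \operatorname{Proj} C$ associated
to $\bigoplus_s M_{s \mbc}$. The functor $\pi_*$ is exact, and for $F$
in $D^b(\coh \XX)$ we have
\begin{equation} \label{push}
\RHom(\cO, F) \cong \RG(\PP^d, \pi_* F).
\end{equation}
Indeed both sides are computed by the \v{C}ech complex of a system of
variables of $C$.

\subsection{The Nakayama functor}

By \cite{HIMO} the category $D^b(\coh \XX)$ has the following two
properties. For all objects $F$ and $F'$ the space
$\bigoplus_i \Hom(F, F'[i])$ is finite dimensional. Moreover
\[ \Se F = F(r\mbc - \one)[d] \]
is a Serre functor, that is, $\Hom(F, \Se F') \cong \Hom(F', F)^*$
naturally.

We normalize the \emph{Nakayama functor} as $\Na = \Se[1-n]$. Since
$n-1 = d+r$, its inverse is the product of commuting functors
\begin{equation} \label{factor}
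\Na^{-1} = (\eps_1) \circ (\eps_2) \circ \cdots \circ (\eps_n)
           \circ \big( (-\mbc)[1] \big)^r.
\end{equation}
We call the twists $(\eps_j)$ the \emph{one-variable functors}. They
play the role of the inverses of the functors $\Na_\mbt^{\eps_j}$ of
\cite{BF}, with $t_j + 2 = p_j$. There is one difference. The $p_j$'th
iterate of $(\eps_j)$ is the twist $(\mbc)$, which is not a
translation. The remaining factor $(-\mbc)[1]$ makes up for this.

\section{Rouquier dimension of Fermat hypersurfaces}

We now state the results. The first holds over any field.

\begin{thm} \label{thmX}
For all exponents $p_1, \ldots, p_n$ we have
\[ d \le \Rdim D^b(\coh \XX) \le d+r-1. \]
\end{thm}

\begin{thm} \label{thmY}
Suppose that the characteristic of $K$ divides none of the $p_j$. Then
\[ d \le \Rdim D^b(\coh Y) \le d+r-1. \]
In particular every weighted Fermat hypersurface satisfies Orlov's
conjecture.
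\end{thm}

\begin{cor} \label{corFermat}
Let $d \geq 1$, and let $p \geq 2$ be invertible in $K$. The derived
category of the hypersurface
$x_1^p + \cdots + x_{d+2}^p = 0$ in $\PP^{d+1}$ has Rouquier dimension
$d$.
\end{cor}

For instance the Fermat quartic surface has Rouquier dimension $2$,
the Fermat quintic threefold has Rouquier dimension $3$, and the
Fermat cubic fourfold has Rouquier dimension $4$. The conclusion
passes to finite quotients.

\begin{cor} \label{corQuot}
Let $Y$ be as in Corollary \ref{corFermat}. Let $f \colon Y \to Z$ be
a finite surjective morphism onto a smooth projective variety, of
degree invertible in $K$. Then $\Rdim D^b(\coh Z) = d$.
\end{cor}

\begin{proof}
The morphism $f$ is flat, and the trace splits
$\cO_Z \to f_* \cO_Y$. So every complex $F$ on $Z$ is a summand of
$f_* f^* F$. Now use Lemma \ref{dense} and \eqref{lower}.
\end{proof}

An example is the classical Godeaux surface, the quotient of the
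Fermat quintic surface by a free action of a group of order five.

We also get information about the categories studied in \cite{BF}. For
$\mbt \in \N^n$ let $\cT_\mbt$ be the bounded derived category of
finitely generated positively $\mbt$-determined modules. These are the
modules over the incidence algebra of the poset $[\mathbf 0, \mbt]$.

\begin{cor} \label{corT}
Let $n \geq 3$. If $\sum_j 1/(t_j+2) \geq 1$ then
$\Rdim \cT_\mbt \le n-2$. Equality holds if the sum equals $1$.
\end{cor}

\begin{proof}
Take $r = 1$ and $p_j = t_j + 2$. The $\LL$-graded singularity
category of $R$ is equivalent to $\cT_\mbt$, see \cite{FU} and
\cite{HIMO}. By the $\LL$-graded form of Orlov's theorem,
\cite{Orlov2} and \cite{HIMO}, it is equivalent to $D^b(\coh \XX)$ if
$\sum 1/p_j = 1$, and to an admissible subcategory of $D^b(\coh \XX)$
if $\sum 1/p_j > 1$. Apply Theorem \ref{thmX}, and in the second case
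apply Lemma \ref{dense} to the projection onto the subcategory.
\end{proof}

\begin{remark}
For $r \geq 2$ Theorem \ref{thmY} does not reach the value predicted
by Orlov. It improves on the general bound $2d$ when $r \le d$. Our
argument uses the diagonal symmetries, and does not apply to a general
hypersurface.
\end{remark}

\section{The Nakayama functor on interval sheaves}

In this section we construct an aisle in $D^b(\coh \XX)$ which is
preserved by every factor in \eqref{factor}.

\begin{defn}
Objects $E_1, \ldots, E_z$ of a triangulated category form an
\emph{exceptional collection} if $\RHom(E_i, E_i) = K$ for all $i$ and
$\RHom(E_i, E_j) = 0$ for $i > j$. The collection is \emph{full} if
every object is an iterated extension of translates of the $E_i$. The
\emph{aisle} generated by the collection is the class of iterated
extensions of the objects $E_i[k]$ with $k \geq 0$, including the zero
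object. An \emph{exceptional aisle} is the aisle generated by a full
exceptional collection.
\end{defn}

An aisle is closed under extensions and under $[1]$. An
autoequivalence takes exceptional aisles to exceptional aisles.

\subsection{Interval sheaves}

For $J \subseteq \{1, \ldots, n\}$ let $\cO_J$ be the object of
$\coh \XX$ given by $R/(x_j : j \in J)$. This module is free over
$C_J = C/(\ell_j : j \in J)$, on the monomials $x^\mbb$ with
$\mbb \in B$ and $b_j = 0$ for $j \in J$. Hence $\cO_J = 0$ if
$|J| > d$.

Suppose $|J| \le d$ and put $e = d - |J|$. Then $C_J$ is a polynomial
ring in $e+1$ variables, in which $\ell_j \neq 0$ for $j \notin J$. So
for $j \notin J$ and $\mby \in \LL$ there is an exact sequence
\begin{equation} \label{step}
0 \to \cO_J(\mby - \eps_j) \xrightarrow{x_j} \cO_J(\mby)
  \to \cO_{J \cup \{j\}}(\mby) \to 0.
\end{equation}
The Koszul complex on the variables of $C_J$ gives an exact sequence
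\begin{equation} \label{koszul}
0 \to \cO_J(\mby - (e+1)\mbc) \to \cdots \to
\cO_J(\mby - i\mbc)^{\binom{e+1}{i}} \to \cdots \to \cO_J(\mby) \to 0.
\end{equation}
Finally, for $\mbb \in B$ and $s \in \Z$, equation \eqref{push} gives
\begin{equation} \label{cohom}
\RHom(\cO, \cO_J(\mbb + s\mbc)) \cong
\begin{cases}
\RG(\PP^e, \cO(s)) & \text{if $b_j = 0$ for all $j \in J$}, \\
0 & \text{otherwise}.
\end{cases}
\end{equation}

\begin{defn}
For $\mba \in B$ let $J(\mba) = \{ j : a_j \neq 0 \}$ and
$e(\mba) = d - |J(\mba)|$. For $s \in \Z$ define the \emph{interval
sheaf}
\[ I_\mba(s) = \cO_{J(\mba)}(\mba + s \mbc), \]
which is zero if $e(\mba) < 0$. For $0 \le k \le e(\mba)$ put
$E_{\mba,k} = I_\mba(-k)[k]$.
\end{defn}

These are analogues of the interval modules of \cite{BF}. The interval
consists of a single degree in the directions $j \in J(\mba)$, and is
unbounded in the other directions.

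\begin{example}
Let $d = 1$, so that $\XX$ is a weighted projective line. The objects
$E_{\mba,k}$ are $\cO$ and $\cO(-\mbc)[1]$, together with $p_j - 1$ of
the $p_j$ simple sheaves at each weighted point.
\end{example}

\begin{lem} \label{exc}
Suitably ordered, the objects $E_{\mba,k}$ form an exceptional
collection.
\end{lem}

\begin{proof}
For $H \subseteq J(\mba)$ let $\eps_H = \sum_{j \in H} \eps_j$. By
\eqref{step} the sheaf $I_\mba(-k)$ has a Koszul resolution whose terms
are sums of the $\cO(\mba - \eps_H - k\mbc)$. Therefore
$\RHom(I_\mba(-k), I_\mbb(-l))$ is an iterated extension of translates
of the complexes
\[ Q_H = \RHom\big(\cO, \,
   \cO_{J(\mbb)}(\mbb - \mba + \eps_H + (k-l)\mbc)\big),
   \qquad H \subseteq J(\mba). \]
Both $\mbb$ and $\mba - \eps_H$ lie in $B$. So by \eqref{cohom}, if
$Q_H \neq 0$ then these two vectors agree in every coordinate
$j \in J(\mbb)$. The other coordinates of $\mbb$ are zero, and thus
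$\mbb \le \mba$.

If $\mbb = \mba$ the same condition forces $H = \emptyset$, whence
\[ \RHom(I_\mba(-k), I_\mba(-l)) \cong \RG(\PP^{e(\mba)}, \cO(k-l)). \]
This is $K$ for $k = l$, and zero for $0 \le k < l \le e(\mba)$. It
follows that we may list the $E_{\mba,k}$ by decreasing value of
$\sum_j a_j$, and for equal $\mba$ by decreasing value of $k$.
\end{proof}

From now on $\cD$ denotes the aisle generated by the $E_{\mba,k}$.

\subsection{Twisting by $\mbc$}

The next lemma is the usual argument for Castelnuovo--Mumford
regularity.

\begin{lem} \label{reg}
Let $\mba \in B$ and $s \in \Z$. Then $I_\mba(s)[k] \in \cD$ for all
$k \geq \max(0, -s)$. In particular $\cD(-\mbc)[1] \subseteq \cD$.
\end{lem}

\begin{proof}
We may assume that $e = e(\mba) \geq 0$ and that $k = \max(0,-s)$. For
$-e \le s \le 0$ the claim holds by definition.

For $s > 0$ we use induction on $s$. By \eqref{koszul}, $I_\mba(s)$ is
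an iterated extension of the objects $I_\mba(s-i)[i-1]$ with
$1 \le i \le e+1$. These lie in $\cD$ since $i - 1 \geq \max(0, i-s)$.

For $s < -e$ we use descending induction. Reading \eqref{koszul} from
the other end, $I_\mba(s)[-s]$ is an iterated extension of the objects
$I_\mba(s+i)[1-i-s]$ with $1 \le i \le e+1$. These lie in $\cD$ since
$s + i \le 0$ and $1-i-s > -(s+i)$.

The last statement follows since
$E_{\mba,k}(-\mbc)[1] = I_\mba(-k-1)[k+1]$.
\end{proof}

\subsection{The one-variable functors}

The functor $(\eps_j)$ moves an interval sheaf one step in direction
$j$. Only the two ends of the range need an argument.

\begin{lem} \label{onevar}
For each $j$ we have $\cD(\eps_j) \subseteq \cD$.
\end{lem}

\begin{proof}
We must show that $E_{\mba,k}(\eps_j) \in \cD$. There are three cases.

First let $a_j = 0$. Then $\mba + \eps_j \in B$, and \eqref{step}
gives a triangle
\[ E_{\mba,k} \to E_{\mba,k}(\eps_j) \to I_{\mba + \eps_j}(-k)[k]
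   \to E_{\mba,k}[1]. \]
The third term is in $\cD$ by Lemma \ref{reg}, and hence so is the
second.

Next let $1 \le a_j \le p_j - 2$. Then
$E_{\mba,k}(\eps_j) = E_{\mba + \eps_j, k}$.

Finally let $a_j = p_j - 1$. Put $\mba' = \mba - a_j \eps_j$ and
\[ M_i = \cO_{J(\mba')}(\mba' + i \eps_j - k\mbc)[k],
   \qquad 0 \le i \le p_j. \]
By \eqref{step} the cone of $x_j \colon M_{i-1} \to M_i$ is
$E_{\mba' + i\eps_j, k}$ for $1 \le i \le p_j - 1$, and it is
$E_{\mba,k}(\eps_j)$ for $i = p_j$. Since $M_0 = E_{\mba',k}$, we get
successively that $M_1, \ldots, M_{p_j-1}$ lie in $\cD$. As
$p_j \eps_j = \mbc$ we also have $M_{p_j} = I_{\mba'}(1-k)[k]$, which
lies in $\cD$ by Lemma \ref{reg}. So $E_{\mba,k}(\eps_j)$ is the cone
of a morphism between two objects of $\cD$, and it lies in $\cD$.
\end{proof}

\begin{prop} \label{stable}
The class $\cD$ is an exceptional aisle in $D^b(\coh \XX)$. For all
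$\mbb \in \N^n$ and $k \geq 0$ we have
\[ \cD(\mbb - k \mbc)[k] \subseteq \cD. \]
\end{prop}

\begin{proof}
The inclusion follows from Lemmas \ref{reg} and \ref{onevar}. It
remains to see that the collection is full. Since
$\cO = E_{\mathbf 0, 0}$, the inclusion shows that every $\cO(\mby)$
has a translate in $\cD$. An exceptional collection generates an
admissible subcategory, so it suffices to show that $F = 0$ when
$\RHom(\cO(\mby), F) = 0$ for all $\mby \in \LL$. By \eqref{push}, for
each $\mbb \in B$ all twists of the complex $\pi_*(F(\mbb))$ on
$\PP^d$ then have zero hypercohomology. So these complexes vanish, and
hence $F$ does.
\end{proof}

\section{Homological algebra of aisles}

In this section $\cT$ is a triangulated category in which
$\bigoplus_i \Hom(F, F'[i])$ is finite dimensional for all $F$ and
$F'$. We show how a chain of exceptional aisles bounds its Rouquier
dimension.

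\subsection{Exceptional aisles}

\begin{lem} \label{aisle}
Let $\cD$ be an exceptional aisle in $\cT$.

a. Every object $F$ fits in a triangle $F' \to F \to F'' \to F'[1]$
with $F' \in \cD$ and $\Hom(\cD, F'') = 0$.

b. There is a finite set of objects whose finite direct sums form a
class $\cP \subseteq \cD$ with
\[ \Hom(\cP, \cD[1]) = 0 \qquad \text{and} \qquad
   \cD \subseteq \cP * \cD[1]. \]

c. For every $F$ and all large $s$ we have $F \in \cD[-s]$ and
$\Hom(\cD[s], F) = 0$.
\end{lem}

\begin{proof}
Let $E_1, \ldots, E_z$ be a full exceptional collection generating
$\cD$.

a. Start with $U = F$. For $i = z, z-1, \ldots, 1$ in turn, replace
$U$ by the cone of the evaluation map
\[ \bigoplus_{k \geq 0} \Hom(E_i[k], U) \otimes E_i[k] \to U. \]
Since $\RHom(E_i,E_i) = K$, the new object receives no nonzero map
from $E_i[k]$ for $k \geq 0$. Since $\RHom(E_j,E_i) = 0$ for $j > i$,
the step does not change $\RHom(E_j, U)$ for such $j$. So the final
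object $F''$ satisfies $\Hom(\cD, F'') = 0$. By the octahedral axiom
the fibre of $F \to F''$ lies in $\cD$.

b. Start with $U = E_i$. For $j = 1, 2, \ldots, z$ in turn, replace
$U$ by the fibre of the coevaluation map
\[ U \to \bigoplus_{k \geq 1} \Hom(U, E_j[k])^* \otimes E_j[k]. \]
The new object has no nonzero map to $E_j[k]$ for $k \geq 1$, and the
step does not change $\RHom(U, E_l)$ for $l < j$. So the final object
$P_i$ satisfies $\Hom(P_i, \cD[1]) = 0$. The cone of $P_i \to E_i$
lies in $\cD[1]$, and therefore $P_i \in \cD$.

Let $\cP$ consist of the finite direct sums of the $P_i$. The class
$\cP * \cD[1]$ contains $E_i[k]$ for all $k \geq 0$. Since
$\Hom(\cP, \cD[1]) = 0$, all extensions in $\cP * \cP$ and in
$\cD[1] * \cP$ split. Hence
\[ \cP * \cD[1] * \cP * \cD[1] \subseteq
   \cP * \cP * \cD[1] * \cD[1] = \cP * \cD[1]. \]
So $\cP * \cD[1]$ is closed under extensions, and it contains $\cD$.

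c. The first statement holds since the collection is full. The second
holds since $\Hom(E_i[k], F) = 0$ for all large $k$.
\end{proof}

\subsection{Chains of aisles}

\begin{prop} \label{chain}
Suppose that $\cT$ has a Serre functor $\Se$, and let $m, h, q \geq 1$.
Let
\[ \cD_0 \supseteq \cD_1 \supseteq \cdots \supseteq \cD_h = \cD_0[q] \]
be exceptional aisles such that
\[ \Se^{-1} \cD_i [m] \subseteq \cD_{i+1}
   \qquad \text{for } 0 \le i < h. \]
Then $\Rdim \cT \le m-1$.
\end{prop}

\begin{proof}
For $0 \le i < h$ choose $\cP_i \subseteq \cD_i$ as in Lemma
\ref{aisle}b. Let $G$ be the sum of the finitely many objects which
generate $\cP_0, \ldots, \cP_{h-1}$. Extend the notation to all
$i \in \Z$ by $\cD_{i+h} = \cD_i[q]$ and $\cP_{i+h} = \cP_i[q]$. The
hypotheses then hold for all $i$, and every $\cP_i$ is contained in
$\langle G \rangle_1$. Let $F$ be any object. We show in three steps
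that $F \in \langle G \rangle_m$.

\medskip
\noindent 1. \emph{Slicing $F$.} By Lemma \ref{aisle}c there are
$u < v$ with $F \in \cD_u$ and $\Hom(\cD_v, F) = 0$. Put $F_u = F$.
For $i = u, \ldots, v-1$ Lemma \ref{aisle}a gives triangles
\[ F_{i+1} \to F_i \to H_i \to F_{i+1}[1] \]
with $F_{i+1} \in \cD_{i+1}$ and $\Hom(\cD_{i+1}, H_i) = 0$. Here
$H_i \in \cD_i$, since it is an extension of $F_{i+1}[1]$ by $F_i$.

As $\cD_v[1] \subseteq \cD_{i+1}$ we have $\Hom(\cD_v, H_i[-1]) = 0$.
By induction it follows that $\Hom(\cD_v, F_i) = 0$ for
$u \le i \le v$. Since $F_v \in \cD_v$ this gives $F_v = 0$. Thus
\[ F \in H_{v-1} * H_{v-2} * \cdots * H_u. \]

\medskip
\noindent 2. \emph{Resolving the slices.} Put
$\cW_i = \cP_i * \cP_i[1] * \cdots * \cP_i[m-1]$. Applying Lemma
\ref{aisle}b repeatedly gives $\cD_i \subseteq \cW_i * \cD_i[m]$. So
there is a triangle $W \to H_i \to D[m] \to W[1]$ with $W \in \cW_i$
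and $D \in \cD_i$. By Serre duality
\[ \Hom(H_i, D[m]) \cong \Hom(\Se^{-1} D[m], H_i)^*. \]
This is zero because $\Se^{-1} D[m] \in \cD_{i+1}$. Hence $H_i$ is a
summand of $W$. Consequently $F$ is a summand of an object in
$\cW_{v-1} * \cdots * \cW_u$.

\medskip
\noindent 3. \emph{Sorting.} Let $\cV_i$ be the class of finite direct
sums of objects from $\cP_i, \ldots, \cP_{v-1}$. Note that
$\cV_i \subseteq \cD_i$. We claim that
\begin{equation} \label{sort}
\cW_{v-1} * \cdots * \cW_i \subseteq
\cV_i * \cV_i[1] * \cdots * \cV_i[m-1]
\qquad \text{for } u \le i < v.
\end{equation}
This is clear for $i = v-1$. If it holds for $i+1$, the left side of
\eqref{sort} is contained in
\[ \cV_{i+1} * \cV_{i+1}[1] * \cdots * \cV_{i+1}[m-1] *
   \cP_i * \cP_i[1] * \cdots * \cP_i[m-1]. \]
For $b \geq a$ we have $\Hom(\cP_i[a], \cV_{i+1}[b+1]) = 0$, since
$\cV_{i+1} \subseteq \cD_i$. So all extensions in
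$\cV_{i+1}[b] * \cP_i[a]$ split, and we get
\[ \cV_{i+1}[b] * \cP_i[a] \subseteq \cP_i[a] * \cV_{i+1}[b]
   \quad (b > a), \qquad
   \cV_{i+1}[a] * \cP_i[a] \subseteq \cV_i[a]. \]
For $a = 0, 1, \ldots, m-1$ in turn, we may therefore move the factor
$\cP_i[a]$ to the left until it meets $\cV_{i+1}[a]$, and merge the
two. This proves \eqref{sort}.

Since $\cV_u \subseteq \langle G \rangle_1$, the case $i = u$ shows
that $F \in \langle G \rangle_m$.
\end{proof}

\begin{example}
The model for our use of the proposition is the category $\cT_\mbt$.
By \cite[Sections 2 and 3]{BF} its Serre functor is
$\Na_\mbt^{\eps_1} \circ \cdots \circ \Na_\mbt^{\eps_n}[n]$, and the
$(t_j+2)$'th iterate of $\Na_\mbt^{\eps_j}$ is $[-2]$. The complexes
with cohomology in degrees $\le 0$ form the aisle $\cA$ generated by
the simple modules. Each $\Na_\mbt^{\eps_j}$ preserves the complexes
with cohomology in degrees $\geq 0$, so its inverse preserves $\cA$.
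The aisles $(\Na_\mbt^{\eps_1})^{-i} \cA$ for $0 \le i \le t_1+2$
therefore form a chain as above, with $q = 2$ and $m = n$. We recover
the known bound $\Rdim \cT_\mbt \le n-1$. On $\XX$ the same kind of
chain will have $m = n-1$.
\end{example}

\section{Proofs of the main theorems}

We now combine Propositions \ref{stable} and \ref{chain}, and then
descend from $\XX$ to $Y$.

\begin{proof}[Proof of Theorem \ref{thmX}]
Let $\cD$ be the aisle of Section 4 and put $p = p_1$. Iterating the
first one-variable functor, define exceptional aisles
\[ \cD_i = \cD(i \eps_1) \quad \text{for } 0 \le i \le p,
   \qquad \cD_{p+1} = \cD[1]. \]
By Proposition \ref{stable} we have $\cD_{i+1} \subseteq \cD_i$ for
$i < p$. Moreover $\cD_p = \cD(\mbc)$, and this contains $\cD[1]$
because $\cD(-\mbc)[1] \subseteq \cD$.

Take $m = n-1$. Then $\Se^{-1}[m] = \Na^{-1} = (\one - r\mbc)[r]$ by
\eqref{factor}. For $i < p$ Proposition \ref{stable} gives
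\[ \Na^{-1} \cD_i =
   \Big( \cD(\one - \eps_1 - r\mbc)[r] \Big) \big((i+1)\eps_1\big)
   \subseteq \cD\big((i+1)\eps_1\big) = \cD_{i+1}. \]
Since $r \geq 1$, it also gives
\[ \Na^{-1} \cD_p = \Big( \cD(\one - (r-1)\mbc)[r-1] \Big)[1]
   \subseteq \cD[1] = \cD_{p+1}. \]
So Proposition \ref{chain} applies with $h = p+1$ and $q = 1$, and
\[ \Rdim D^b(\coh \XX) \le n-2 = d+r-1. \]

For the lower bound let $R' = R[x_1^{-1}, \ldots, x_n^{-1}]$. This
ring has a unit in every degree of $\LL$. So its finitely generated
graded modules are equivalent to $\coh U$, where $U$ is the spectrum
of its degree zero part. Here $U$ is the complement in $\PP^d$ of the
hyperplanes $\ell_j = 0$. Localization kills the modules of finite
length, and every bounded complex of finitely generated graded
$R'$-modules is the localization of such a complex over $R$. We get an
essentially surjective exact functor
$D^b(\coh \XX) \to D^b(\coh U)$, and conclude by Lemma \ref{dense}
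and \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmY}]
Let $\delta \colon \LL \to \Z$ be given by $\delta(\eps_j) = N/p_j$.
It is surjective since these numbers have no common factor. Its kernel
$\Gamma$ meets $\Z\mbc$ trivially, so it embeds in
$\LL/\Z\mbc = \prod_j \Z/p_j$. Hence $|\Gamma|$ is invertible in $K$.

Let $\Phi$ be the functor which regards an $\LL$-graded $R$-module as
$\Z$-graded by means of $\delta$. For a $\Z$-graded module $M$ let
$\Psi M$ be the $\LL$-graded module with
$(\Psi M)_\mby = M_{\delta(\mby)}$, on which $x_j$ acts as it does on
$M$. Both functors are exact, and they preserve finite generation and
finite length. They therefore induce functors between
$D^b(\coh \XX)$ and $D^b(\coh Y)$. We have
\[ (\Phi \Psi M)_i = \bigoplus_{\delta(\mby) = i} M_i. \]
The diagonal map $M \to \Phi\Psi M$ and the sum map
$\Phi \Psi M \to M$ are $R$-linear and natural in $M$. Their
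composition is multiplication by $|\Gamma|$. So every object $F$ of
$D^b(\coh Y)$ is a summand of $\Phi \Psi F$. Lemma \ref{dense} and
Theorem \ref{thmX} now give
\[ \Rdim D^b(\coh Y) \le \Rdim D^b(\coh \XX) \le d+r-1. \]

The lower bound is proved as for $\XX$. Since $\delta$ is surjective,
the ring $R'$ has a unit in every degree of $\Z$. It is \'etale over
$C[\ell_1^{-1}, \ldots, \ell_n^{-1}]$ since the $p_j$ are invertible
in $K$. So its degree zero part is a reduced finitely generated
$K$-algebra of dimension $d$, and Lemma \ref{dense} and \eqref{lower}
apply.
\end{proof}

\end{document}
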